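\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Denseness of Uniform Localization]{Uniformly Localized Limit-Periodic Schr\"odinger Operators Are Dense}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that uniform localization of eigenfunctions is dense among limit-periodic Schr\"odinger operators on $\Z$. Over any Cantor group with a minimal translation, and more generally over any aperiodic zero-dimensional system, every continuous sampling function is within $\eps$ of one that is uniformly localized for all phases, with decay rate $c\log(1+\eps^2)$. This rate is optimal up to the absolute constant $c$. In contrast, continuous quasi-periodic potentials are never uniformly localized. On $\Z^d$, uniform localization occurs for arbitrarily small limit-periodic potentials, but it is not dense when $d\ge4$.
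\end{abstract}

\maketitle

\section{Introduction}

This paper asks how often a discrete Schr\"odinger operator has uniformly localized eigenfunctions (ULE), that is, a basis of eigenvectors which obey one and the same exponential bound around their centers. The notion is due to del Rio, Jitomirskaya, Last, and Simon \cite{dj}, who showed that it fails for the Anderson model and for the almost Mathieu operator; see also \cite{j}.

The known examples are special. P\"oschel \cite{p} constructed limit-periodic ones at large coupling by a KAM scheme. Building on his theorem, Damanik and Gan \cite{dg3} showed that a Cantor group with a minimal translation carries a sampling function with ULE for all phases, provided that its periods grow at most like $n_{k+1}\le n_k^m$. They gave examples on $\Z^d$ in \cite{dg4}, and Han \cite{h} proved that uniformity in the phase is automatic over minimal systems. Further examples are Chulaevsky's hierarchical potentials at large coupling \cite{ch}, monotone (hence discontinuous) quasi-periodic potentials in regions of positive Lyapunov exponent \cite{jk}, and the unbounded Maryland model; see the recent survey \cite{ps}. We know of no earlier construction of arbitrarily small potentials with ULE throughout the spectrum.

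Weaker forms of localization are known to be common. Avila \cite{a} obtained positive Lyapunov exponents for a dense set of sampling functions on a Cantor group. Damanik and Gorodetski \cite{dgo} proved that pure point spectrum is dense in the space of all limit-periodic potentials, and Avila and Damanik \cite{ad} recently proved that it is generic in $\ell^\infty(\Z)$. These theorems do not give bounds that are uniform in the eigenfunction.

We show that ULE itself is dense, over every Cantor group. Neither a condition on the periods nor large coupling is needed, and the group structure plays no role. We also determine the best possible decay rate, up to an absolute factor, in terms of the size of the perturbation. In particular, we answer Problem~1 of \cite{dg3}, which asks for a dense set of sampling functions with almost sure pure point spectrum, and the closing question of that paper, which asks for positive Lyapunov exponents in addition. We then show that the theorem does not extend to tori, nor to $\Z^d$ with $d\ge4$. Dimensions two and three remain open.

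The proof does not use P\"oschel's theorem. A first perturbation places, in every long interval, a barrier for every energy. Here we use the operator of Kunz and Souillard \cite{ks}, estimated by an uncertainty principle in the spirit of \cite{svw}, and Avila's idea \cite{a} of concatenating blocks that serve different energies. Much smaller perturbations then separate the spectra of disjoint intervals on all scales. That the absence of resonances yields localization is the principle of multiscale analysis \cite{vdk}, and it is used for uniform bounds in \cite{ch,ps}. We give a short version based on weighted maxima of solutions. The counterexample for $d\ge4$ combines two known facts: Chern numbers obstruct localization \cite{bes,lt,psb}, and real Bloch bundles can have a nonzero second Chern number \cite{dng}. Our contribution there is to realize such a bundle by a scalar potential.

\section{Model and Results}

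For a bounded $V:\Z\to\R$, let $H_V$ act on $\ell^2(\Z)$ by
\[
[H_Vu](n)=u(n+1)+u(n-1)+V(n)u(n).
\]
On $\Z^d$ we sum over the $2d$ nearest neighbors, and $|n|$ is the $\ell^1$ norm. Given a homeomorphism $T$ of a compact space $\Omega$ and $f\in C(\Omega,\R)$, we write $H_{f,\om}$ for the operator with potential $V(n)=f(T^n\om)$.

\begin{defn}
An orthonormal family $\{u_j\}$ is uniformly localized, with constant $C$ and decay rate $r>0$, if there are centers $m_j$ such that $|u_j(n)|\le Ce^{-r|n-m_j|}$ for all $j$ and $n$. An operator has ULE if it has a uniformly localized orthonormal basis of eigenvectors. A sampling function $f$ has ULE if every $H_{f,\om}$ does, with $C$ and $r$ independent of $\om$.
\end{defn}

Each such $u_j$ has half of its mass within a distance of $m_j$ that depends only on $C,r,d$. By Bessel's inequality, the number of $j$ with a given center is therefore bounded in terms of $C,r,d$. Hence
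\begin{equation}\label{e.corr}
\sum_j|u_j(m)u_j(n)|\le C'(1+|m-n|)^de^{-r|m-n|}.
\end{equation}
For an eigenbasis, the left side dominates $\sup_t|\langle\delta_m,e^{-itH}\delta_n\rangle|$. Thus ULE implies uniform dynamical localization \cite{dj}.

Here is the main result.

\begin{thm}\label{t.main}
There is an absolute constant $c>0$ with the following property. Let $T$ be a homeomorphism without periodic points of a totally disconnected compact Hausdorff space $\Omega$. For every $f\in C(\Omega,\R)$ and every $\eps>0$, there is $g\in C(\Omega,\R)$ with $\|g-f\|_\infty<\eps$ that has ULE with decay rate $c\log(1+\eps^2)$.
\end{thm}

A Cantor group is a totally disconnected compact Abelian group without isolated points. A minimal translation of such a group has no periodic points. Neither does the shift on the Stone--\v Cech compactification $\beta\Z$, and $C(\beta\Z,\R)=\ell^\infty(\Z,\R)$. We obtain the following.

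\begin{coro}
{\rm (a)} For every Cantor group $\Omega$ and every minimal translation, the sampling functions with ULE are dense in $C(\Omega,\R)$.

{\rm (b)} The potentials $V$ for which $H_V$ has ULE are dense in $\ell^\infty(\Z,\R)$.
\end{coro}

The next theorem shows that the Lyapunov exponent of these operators is positive at all energies. Applied with $f=0$, it also shows that the rate in Theorem~\ref{t.main} is optimal for all $\eps>0$, apart from the value of $c$.

\begin{thm}\label{t.rate}
Suppose $g\in C(\Omega,\R)$ has ULE with decay rate $r$. Let $\mu$ be a $T$-ergodic probability measure and $\mathcal L$ the associated Lyapunov exponent. Then
\[
r\le\inf_{E\in\R}\mathcal L(E)\le\frac12\log\Big(1+\frac12\int g^2\,d\mu\Big).
\]
\end{thm}

The absence of periodic points is obviously necessary in Theorem~\ref{t.main}. Total disconnectedness cannot be dropped either.

\begin{thm}\label{t.torus}
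Let $T$ be a minimal translation of a torus $\T^\nu$ and let $f\in C(\T^\nu,\R)$. Then $H_{f,\om}$ does not have ULE for any $\om$.
\end{thm}

Finally, let $\Omega$ be a Cantor group with a minimal translation $T$. Letting $\Z^d$ act on $\Omega^d$ coordinatewise, we obtain limit-periodic operators on $\ell^2(\Z^d)$.

\begin{thm}\label{t.zd}
{\rm (a)} For every $d$, each function $f_1(\om_1)+\dots+f_d(\om_d)$ with $f_i\in C(\Omega,\R)$, and in particular the zero function, is a uniform limit of continuous sampling functions with ULE.

{\rm (b)} Let $d\ge4$. For every sufficiently large $N$, there are an $N\Z^d$-periodic $V$ and $\eps>0$ such that $H_{V'}$ does not have ULE for any $V':\Z^d\to\R$ with $\|V'-V\|_\infty<\eps$. Consequently, ULE is not dense in $C(\Omega^d,\R)$.
\end{thm}

Sections~\ref{s.tilings} and \ref{s.barriers} provide the two kinds of perturbation, and Section~\ref{s.main} combines them to prove Theorem~\ref{t.main}. The other theorems are proved in Sections~\ref{s.limits} and \ref{s.zd}. The standard facts about one-dimensional operators that we quote can be found in \cite{df}.

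\section{Tilings and Separated Spectra}\label{s.tilings}

In this section, $(\Omega,T)$ is as in Theorem~\ref{t.main}. The clopen sets form a base of the topology, and the locally constant functions are dense in $C(\Omega,\R)$. Intervals of sites are subsets of $\Z$, and $H^I$ denotes the restriction of $H$ to $\ell^2(I)$.

\begin{defn}
A clopen set $K\subset\Omega$ is an $L$-tiling if, for every $\om$, the set $\{n:T^n\om\in K\}$ is the set of left endpoints of a partition of $\Z$ into intervals $J$ with $L\le|J|<2L$. These intervals are called tiles. The star $J^*$ of a tile $J$ is the union of $J$ and the two adjacent tiles.
\end{defn}

We will change potentials tile by tile. Suppose that the same rule is used for all tiles and all orbits, and that it depends only on the values of finitely many locally constant functions within a bounded distance of the tile. Then the change has the form $h(T^n\om)$ with $h$ locally constant. We call such a rule \emph{local}.

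The following is a form of Krieger's marker lemma \cite{kr}.

\begin{lemma}\label{l.markers}
There is an $L$-tiling for every $L\in\Z_+$. Given an $L$-tiling $K$ and $R\in\Z_+$, there is a partition of $K$ into at most $2R/L+1$ clopen sets, called colors, such that along any orbit distinct left endpoints of the same color are at least $R$ apart.
\end{lemma}

\begin{proof}
Let $X$ be clopen. Since there are no periodic points, $X$ is a union of clopen sets $U_1,\dots,U_s$ with $U_i\cap T^nU_i=\emptyset$ for $0<|n|<R$. Put
\[
Y_0=\emptyset,\qquad Y_i=Y_{i-1}\cup\Big(U_i\setminus\bigcup_{|n|<R}T^nY_{i-1}\Big).
\]
Then $Y=Y_s\subset X$ is clopen, $Y\cap T^nY=\emptyset$ for $0<|n|<R$, and $X\subset\bigcup_{|n|<R}T^nY$. For $X=\Omega$ and $R=L$, the set $Y$ is an $L$-tiling.

For the second claim, apply the construction to $X=K$ to get the first color, then to the rest of $K$, and so on. A point that is left after $q$ rounds has $q$ other points of $K$ at distance less than $R$ along its orbit. Hence $q\le2R/L$.
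\end{proof}

\begin{lemma}\label{l.separation}
Suppose we are given a locally constant $g$, an $L$-tiling, an integer $R\ge6L$, and $\eta>0$. There is a locally constant $h$ with $0\le h\le\eta$ such that the following holds for every $\om$. The sequence $h(T^n\om)$ is constant on each tile, and
\[
\dist\big(\sigma(H_{g+h,\om}^{J^*}),\sigma(H_{g+h,\om}^{J'^*})\big)\ge\eta R^{-30R/L}
\]
for all tiles $J,J'$ with $\dist(J,J')\le R$ and $J^*\cap J'^*=\emptyset$.
\end{lemma}

\begin{proof}
Call such tiles $J,J'$ partners. Color the tiles with $q\le5R/L$ colors, so that left endpoints of the same color are at least $2R$ apart. The left endpoints of partners differ by less than $R+2L$, and those of tiles whose stars meet differ by less than $4L$. Since $R+6L\le2R$, the stars of the tiles of color $i$ are pairwise disjoint, and none of them meets the star of a partner of a tile of color $i$.

Let $t_i=\frac\eta2(240R^2)^{1-i}$. We proceed in rounds $i=1,\dots,q$. In round $i$, for each tile $J$ of color $i$, we add a constant $t\in[0,t_i]$ to the current potential on $J^*$. This shifts $\sigma(H^{J^*})$ by $t$, and the round does not affect $\sigma(H^{J'^*})$ for any partner $J'$ of $J$.

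There are at most $4R/L$ partners, and a star has fewer than $6L$ sites. So there are at most $144RL\le24R^2$ differences $E'-E$ with $E\in\sigma(H^{J^*})$ and $E'\in\sigma(H^{J'^*})$ for some partner $J'$. One of the points $jt_i/(24R^2)$, $0\le j\le24R^2$, therefore has distance at least $t_i/(48R^2)=5t_{i+1}$ from all these differences. Let $t$ be the smallest such point. This is a local rule.

The later rounds move each eigenvalue by at most $\sum_{j>i}t_j\le2t_{i+1}$. The final distance between the spectra is thus at least $t_{i+1}\ge t_{q+1}\ge\eta R^{-6q}$, where we used $R\ge6$. The total change $h$ satisfies $0\le h\le\sum t_i\le\eta$.
\end{proof}

\section{Barriers}\label{s.barriers}

For an interval $I=[b,b']$, the transfer matrix is
\[
A_I^V(E)=A(E-V(b'))\cdots A(E-V(b)),\qquad A(v)=\begin{pmatrix}v&-1\\1&0\end{pmatrix}.
\]
For $a>0$ we set
\[
\beta(a)=\frac{\log(1+a^2)}{80000}.
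\]

\begin{lemma}\label{l.moment}
For every $a>0$ there is a finitely supported probability measure $\nu$ on $[-a,a]$ with the following property. If $\ell$ is even and $W(1),\dots,W(\ell)$ are independent with law $\nu$, then for all real $V$ and $E$,
\[
\mathbb E\,\|A^{V+W}_{[1,\ell]}(E)\|^{-1}\le e^{-2\beta(a)\ell}.
\]
\end{lemma}

\begin{proof}
Consider the unitary representation of $\mathrm{SL}(2,\R)$ on $L^2(\R)$ given by
\[
[\rho(G)\phi](x)=\frac1{|g_3x+g_4|}\,\phi\Big(\frac{g_1x+g_2}{g_3x+g_4}\Big),\qquad G^{-1}=\begin{pmatrix}g_1&g_2\\g_3&g_4\end{pmatrix}.
\]
The unit vector $\phi_0(x)=(\pi(1+x^2))^{-1/2}$ satisfies $\rho(G)\phi_0\ge\|G\|^{-1}\phi_0$ pointwise. Hence $\|G\|^{-1}\le\langle\phi_0,\rho(G)\phi_0\rangle$. Moreover $\rho(A(v))=\tau_vU$, where
\[
[\tau_v\phi](x)=\phi(x-v),\qquad[U\phi](x)=|x|^{-1}\phi(-1/x).
\]
Let $M=\int\tau_{-s}\,d\nu(s)$. By independence, $\mathbb E\,\rho(A^{V+W}_{[1,\ell]}(E))$ is a product of $\ell$ factors $\tau_{E-V(n)}MU$. Since $M$ commutes with translations, two consecutive factors have a product of norm $\|MUM\|$. It therefore suffices to find $\nu$ with
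\begin{equation}\label{e.mum}
\|MUM\|\le(1+a^2)^{-1/20000}.
\end{equation}
Let $P$ be multiplication by the indicator function of $[-1,1]$, and note that $U(1-P)=PU$.

For $a\le1$, take $\nu=\frac12(\delta_a+\delta_{-a})$. Then
\begin{equation}\label{e.par}
\|M\phi\|^2=\|\phi\|^2-\tfrac14\|\tau_{2a}\phi-\phi\|^2 .
\end{equation}
Let $\theta=a/40$, and suppose that $\|\phi\|=1$ and $\|MUM\phi\|^2>1-\theta^2$. The function $\chi=M\phi$ then obeys $1-\theta^2<\|MU\chi\|^2\le\|\chi\|^2\le1$. By \eqref{e.par}, $\|\tau_{2a}\xi-\xi\|\le2\theta$ for $\xi=\phi$ and for $\xi=U\chi$. The same holds for $\xi=\chi$, because $M$ is a contraction that commutes with $\tau_{2a}$.

Put $s=2a\lceil1/a\rceil\ge2$. For $\xi\in\{\chi,U\chi\}$ we get $\|\tau_{\pm s}\xi-\xi\|\le4\theta/a=1/10$. So the norm of $\xi$ on each of the three non-overlapping intervals $[-1,1]$ and $[-1,1]\pm s$ is at least $\|P\xi\|-1/10$. Consequently $\|P\xi\|\le3^{-1/2}+1/10<0.68$, and
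\[
\|\chi\|^2=\|P\chi\|^2+\|PU\chi\|^2<0.93<1-\theta^2,
\]
a contradiction. Thus $\|MUM\|\le(1-\theta^2)^{1/2}\le e^{-a^2/3200}$, which implies \eqref{e.mum}. For $1\le a\le16$, the measure chosen for $a=1$ still satisfies \eqref{e.mum}.

For $a\ge16$, let $\nu$ be uniform on the $m\ge a-1$ even integers in $[-a,a]$. The corresponding translates of $[-1,1]$ do not overlap, so $\|PM\|=\|MP\|=m^{-1/2}$. From $MUM=MPUM+MUPM$ we get $\|MUM\|\le2(a-1)^{-1/2}\le a^{-1/5}$, and \eqref{e.mum} follows again.
\end{proof}

A single block may have exceptional energies. With two blocks we can avoid them all.

\begin{lemma}\label{l.barrier}
Let $a,B>0$ and $\beta=\beta(a)$. For all sufficiently large even $\ell$ and every $V:[1,2\ell]\to\R$, there is $W$ with $\|W\|_\infty\le2a$ such that
\[
\max\big\{\|A^{V+W}_{[1,\ell]}(E)\|,\|A^{V+W}_{[\ell+1,2\ell]}(E)\|\big\}\ge e^{\beta\ell}\qquad\text{for all }|E|\le B.
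\]
\end{lemma}

\begin{proof}
Take $W$ random as in Lemma~\ref{l.moment}. Let $A_1(E),A_2(E)$ be the two transfer matrices, and define, with the Hilbert--Schmidt norm,
\[
Z_i=\{E\in[-B-a,B+a]:\|A_i(E)\|_{\rm HS}^2\le2e^{2\beta\ell}\}.
\]
At the other energies of this interval we have $\|A_i(E)\|>e^{\beta\ell}$. By Markov's inequality, a given $E$ lies in $Z_i$ with probability at most $\sqrt2e^{-\beta\ell}$. By Fubini's theorem, we can fix $W$ on each block so that $Z_i$ has Lebesgue measure at most $3(B+a)e^{-\beta\ell}$.

Since $\|A_i(E)\|^2_{\rm HS}$ is a polynomial of degree $2\ell$, the set $Z_i$ is a union of at most $2\ell$ intervals. So the difference set $Z_1-Z_2$ has measure at most $12\ell(B+a)e^{-\beta\ell}$, which is less than $a$ for large $\ell$. Choose $t\in[0,a]\setminus(Z_1-Z_2)$ and add $t$ to $W$ on the second block. This replaces $A_2(E)$ by $A_2(E-t)$, and we cannot have both $E\in Z_1$ and $E-t\in Z_2$.
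\end{proof}

For a real solution $\psi\ne0$ of $H_V\psi=E\psi$, not necessarily in $\ell^2$, write $\Psi_n=(\psi(n+1),\psi(n))^\top$. A large transfer matrix forces every solution to be relatively small somewhere.

\begin{lemma}\label{l.dip}
Let $I=[b,b']$ have length $\ell$, and suppose $\|A(E-V(n))\|\le D$ on $I$. Then
\[
\min_{b-1\le n\le b'}\|\Psi_n\|\le\Big(\frac{2\ell D}{\|A^V_I(E)\|}\Big)^{1/2}\max_{b-1\le n\le b'}\|\Psi_n\|.
\]
\end{lemma}

\begin{proof}
Let $\kappa\ge1$ be the ratio of the maximum to the minimum. Use at each site the oriented orthonormal frame whose first vector is $\Psi_n/\|\Psi_n\|$. In these frames, $A(E-V(n))$ is upper triangular, with diagonal entries $(\|\Psi_n\|/\|\Psi_{n-1}\|)^{\pm1}$ and a corner entry bounded by $D$. The diagonal entries of the product are at most $\kappa$, and its corner entry is a sum of $\ell$ terms bounded by $D\kappa^2$. Hence $\|A_I^V(E)\|\le2\ell D\kappa^2$.
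\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.main}

Given $f$ and $\eps$, put
\[
a=\eps/4,\quad\beta=\beta(a),\quad\gamma=\beta/40,\quad B=\|f\|_\infty+\eps+2,\quad D=2B+1.
\]
If $\|V\|_\infty\le\|f\|_\infty+\eps$, then $\sigma(H_V)\subset[-B,B]$, and $\|A(E-V(n))\|\le D$ for $|E|\le B$. Let $N\ge48$ be an even integer, which we take large depending only on these constants. For $k\ge0$, define
\[
L_k=N^{k+3},\qquad R_k=48(k+2)^2L_{k+1},\qquad\delta_k=e^{-\gamma L_k/2}.
\]
Let $\ell=L_0/2$, $\eta_0=\eps/8$, and $\eta_k=D^{-L_{k-1}}$ for $k\ge1$.

Put $s_k=\eta_kR_k^{-30R_k/L_k}$. Since $R_k/L_k=48(k+2)^2N$, we have $\sup_kL_k^{-1}|\log s_k|\to0$ as $N\to\infty$. Also $\sum_{j>k}\eta_j\le2D^{-L_k}$. For large $N$ we therefore have
\begin{equation}\label{e.room}
s_k>2\delta_k+2\sum_{j>k}\eta_j\qquad\text{for all }k\ge0.
\end{equation}

Fix an $L_k$-tiling for each $k$, and call its tiles $k$-tiles. Choose a locally constant $f_0$ with $\|f-f_0\|_\infty<\eps/8$. Apply Lemma~\ref{l.barrier}, with $B+\eps$ in place of $B$, to $f_0$ on the first $2\ell$ sites of each $0$-tile. Making one choice for each of the finitely many patterns that occur, we obtain a locally constant $w$ with $\|w\|_\infty\le\eps/2$. Then, for $k=0,1,\dots$, let $h_k$ be given by Lemma~\ref{l.separation}, applied to $f_0+w+h_0+\dots+h_{k-1}$, the $L_k$-tiling, $R_k$, and $\eta_k$. Set
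\[
g=f_0+w+\sum_{k\ge0}h_k.
\]
This function is continuous, and $\|g-f\|_\infty<\eps$ for large $N$.

Fix $\om$, and write $V(n)=g(T^n\om)$ and $H=H_V$. We have the following two properties.

\begin{itemize}
\item[(B)] For every $|E|\le B$, every $0$-tile contains an interval $I$ of length $\ell$ with $\|A_I^V(E)\|\ge\frac12e^{\beta\ell}$.
\item[(S)] If $J,J'$ are $k$-tiles with $\dist(J,J')\le R_k$ and $J^*\cap J'^*=\emptyset$, then $\dist(\sigma(H^{J^*}),\sigma(H^{J'^*}))>2\delta_k$.
\end{itemize}

Indeed, $h_0$ is constant on each $0$-tile, so there it only shifts the energy, by at most $\eps/8$. The later terms change a transfer matrix of length $\ell$ by at most $\ell D^{\ell}\cdot2D^{-2\ell}\le\frac12$. This gives (B). Property (S) follows from Lemma~\ref{l.separation} and \eqref{e.room}.

Now fix $|E|\le B$ and a real solution $\psi\ne0$ of $H\psi=E\psi$. Call a site $x$ a \emph{$\kappa$-peak} if
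\[
|\psi(n)|\le|\psi(x)|e^{\kappa|n-x|}\qquad\text{for all }n\in\Z.
\]
Then $\psi(x)\neq0$, and $x$ is also a $\kappa'$-peak for $\kappa'\ge\kappa$. By the triangle inequality, for any $y$, a point where $n\mapsto|\psi(n)|e^{-\kappa|n-y|}$ attains its maximum is a $\kappa$-peak. Let
\[
\gamma_k=\frac{k+2}{k+1}\,\gamma,\qquad\text{so that}\qquad\gamma<\gamma_k\le2\gamma,\quad\frac{\gamma_k}{\gamma_k-\gamma_{k+1}}=(k+2)^2.
\]

\begin{lemma}\label{l.peaks}
The following statements hold for every $k\ge0$.
\begin{itemize}
\item[$(\mathrm P_k)$] If a $k$-tile $J$ contains a $\gamma_k$-peak, then $\dist(E,\sigma(H^{J^*}))\le\delta_k$.
\item[$(\mathrm Q_k)$] If $x$ is a $\gamma_{k+1}$-peak and $24L_k\le|y-x|\le24L_{k+1}$, then
\[
|\psi(y)|\le|\psi(x)|e^{-\gamma(|y-x|-12L_k)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We begin with $(\mathrm P_0)$. Let $x\in J$ be a $\gamma_0$-peak. At distance at most $4L_0$ from $x$ we have $|\psi|\le|\psi(x)|e^{8\gamma L_0}$. Apply (B) and Lemma~\ref{l.dip} in the two tiles adjacent to $J$. Since $\beta\ell/2=10\gamma L_0$, we find $n_-<x\le n_+$ with $[n_-+1,n_+]\subset J^*$ and
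\[
\|\Psi_{n_\pm}\|\le2(L_0D)^{1/2}e^{-2\gamma L_0}|\psi(x)|.
\]
Let $u$ equal $\psi$ on $[n_-+1,n_+]$ and vanish elsewhere. Then $\|u\|\ge|\psi(x)|$, and for large $N$,
\[
\|(H^{J^*}-E)u\|\le\|\Psi_{n_-}\|+\|\Psi_{n_+}\|\le\delta_0\|u\|.
\]
This proves $(\mathrm P_0)$.

Next we show that $(\mathrm P_k)$ implies $(\mathrm Q_k)$. Let $x,y$ be as in $(\mathrm Q_k)$, and put $F(n)=|\psi(n)|e^{-\gamma_k|n-y|}$. Since $\gamma_k>\gamma_{k+1}$, the function $F$ tends to zero at infinity. It attains its maximum at some $x'$, which is a $\gamma_k$-peak. From $F(x')\ge F(x)$ and $|\psi(x')|\le|\psi(x)|e^{\gamma_{k+1}|x'-x|}$ we obtain
\[
\gamma_k\big(|x'-x|-|x-y|\big)\le\gamma_k|x'-y|\le\gamma_{k+1}|x'-x|+\gamma_k|x-y|.
\]
Hence $|x'-x|\le2(k+2)^2|x-y|\le R_k$. Both $x$ and $x'$ are $\gamma_k$-peaks. By $(\mathrm P_k)$ and (S), the stars of their $k$-tiles must meet, so that in fact $|x'-x|<6L_k$. It follows that
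\[
|\psi(y)|=F(y)\le F(x')\le|\psi(x)|e^{\gamma_k|x'-x|-\gamma_k|x'-y|}\le|\psi(x)|e^{-\gamma_k(|y-x|-12L_k)},
\]
which gives $(\mathrm Q_k)$.

Finally, $(\mathrm Q_k)$ implies $(\mathrm P_{k+1})$. Let $x$ be a $\gamma_{k+1}$-peak in a $(k+1)$-tile $J$. The two sites just outside $J^*$ are at a distance between $L_{k+1}$ and $4L_{k+1}$ from $x$. So the restriction $u$ of $\psi$ to $J^*$ obeys
\[
\|(H^{J^*}-E)u\|\le2|\psi(x)|e^{-\gamma(L_{k+1}-12L_k)}\le2e^{-3\gamma L_{k+1}/4}\|u\|\le\delta_{k+1}\|u\|.\qedhere
\]
\end{proof}

Suppose now that $\psi$ is polynomially bounded. Then $|\psi(n)|e^{-\gamma|n|}$ attains its maximum at some $x$. This site is a $\gamma$-peak, and hence a $\gamma_k$-peak for every $k$. The statements $(\mathrm Q_k)$ give $|\psi(y)|\le|\psi(x)|e^{-\gamma|y-x|/2}$ for $|y-x|\ge24L_0$. Using the definition of a peak for the remaining $y$, we get
\begin{equation}\label{e.final}
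|\psi(y)|\le e^{36\gamma L_0}|\psi(x)|\,e^{-\gamma|y-x|/2}\qquad\text{for all }y\in\Z.
\end{equation}
By Schnol's theorem, the spectral measures of $H$ are carried by the energies that admit a nonzero polynomially bounded solution, which we may take to be real. By \eqref{e.final}, all such energies in $[-B,B]$ are eigenvalues. So $H$ has an orthonormal basis of real eigenvectors, and each of them satisfies \eqref{e.final} with $|\psi(x)|\le1$. The constants do not depend on $\om$. By concavity of the logarithm,
\[
\frac\gamma2=\frac{\log(1+\eps^2/16)}{6400000}\ge10^{-9}\log(1+\eps^2).
\]
Theorem~\ref{t.main} follows, with $c=10^{-9}$. \hfill\qedsymbol

\section{Proofs of Theorems~\ref{t.rate} and \ref{t.torus}}\label{s.limits}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
Let $\operatorname{Im}z>0$ and $u=(H_{g,\om}-z)^{-1}\delta_0$. Then $u(0)\ne0$, and $u$ solves the difference equation at all sites $n\ge1$. By \eqref{e.corr}, $|u(n)|\le C_z(1+n)e^{-rn}$ for $n\ge0$. The inverse of $A_{[1,n]}(z)$ has the same norm as $A_{[1,n]}(z)$, and it maps $(u(n+1),u(n))^\top$ to $(u(1),u(0))^\top$. Hence $\mathcal L(z)\ge r$. Since $\mathcal L$ is upper semicontinuous on $\C$, we also have $\mathcal L\ge r$ on $\R$.

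For the second inequality, we use the Thouless formula $\mathcal L(E)=\int\log|E-x|\,dk(x)$. The density of states measure $dk$ satisfies $\int x^2\,dk=2+\int g^2\,d\mu$. Let $\lambda_s$ be the semicircle law on $[-2s,2s]$. Its logarithmic potential obeys
\[
\int\log|E-x|\,d\lambda_s(E)\le\frac{x^2}{4s^2}-\frac12+\log s\qquad\text{for all }x\in\R.
\]
Indeed, for $s=1$ the left side is even, equals $x^2/4-1/2$ on $[-2,2]$, and has derivative $(x-\sqrt{x^2-4})/2\le x/2$ for $x>2$. The general case follows by scaling. Choosing $s^2=1+\frac12\int g^2\,d\mu$ and integrating against $dk$, we find $\int\mathcal L\,d\lambda_s\le\log s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.torus}]
Write $H_\om=H_{f,\om}$, and suppose that one of these operators has ULE. Han \cite[Theorem~1.1$'$]{h} proved that, for minimal $T$ and continuous $f$, every $H_\om$ then has ULE, with constants independent of $\om$. All eigenvalues are simple. In this proof, eigenvectors are real and normalized. The uniform bound gives the following compactness property: if $\om_m\to\om$ and $\psi_m$ are eigenvectors of $H_{\om_m}$ with bounded centers, then a subsequence converges in $\ell^2$ to an eigenvector of $H_\om$.

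We claim that for every $\delta>0$ there is $\eta>0$ such that, if $\dist(\om,\om')<\eta$, every eigenvector of $H_\om$ is within $\delta$ of an eigenvector of $H_{\om'}$. Otherwise, take counterexamples $\om_m,\om'_m,\psi_m$ with $\dist(\om_m,\om_m')\to0$. Since $T$ is an isometry, we may assume that $\psi_m$ has center $0$, that $\om_m,\om'_m\to\om$, and that $\psi_m\to\psi$.

Expand $\psi_m$ in the eigenbasis of $H_{\om_m'}$. The coefficients decay exponentially with the distance of the center from $0$, and centers have bounded multiplicity. So there are eigenvectors $\phi_m$ of $H_{\om'_m}$ with bounded centers and $\inf_m|\langle\phi_m,\psi_m\rangle|>0$. A subsequence converges to an eigenvector of $H_\om$ that is not orthogonal to $\psi$, and hence equals $\pm\psi$. This contradiction proves the claim.

Fix $\om$, and let $O$ be the open ball around it whose radius $\eta$ corresponds to $\delta=1/2$. Distinct eigenvectors of one operator are at least $\sqrt2$ apart. So for $\om'\in O$, passing to the nearest eigenvector is a bijection from the eigenvectors of $H_\om$ to those of $H_{\om'}$. By the claim with small $\delta$, the image of each eigenvector depends continuously on $\om'$. The eigenvalues of $H_{\om'}$ can thus be listed as continuous functions $E_j(\om')$ on $O$. By simplicity, no two of these functions agree at any point. As $O$ is connected, their order is constant.

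It follows that the $T$-invariant set $Z=\{\om:H_\om\text{ has a largest eigenvalue}\}$ is open. The spectrum $\Sigma$ is independent of $\om$ and is the closure of the set of eigenvalues. So $\om\in Z$ if and only if $\max\Sigma$ is an eigenvalue of $H_\om$. Take eigenvalues that tend to $\max\Sigma$ and translate their centers to $0$. The compactness property shows that $Z\neq\emptyset$, and minimality then gives $Z=\T^\nu$. This contradicts Pastur's theorem that a fixed energy is almost surely not an eigenvalue of a one-dimensional ergodic Schr\"odinger operator.
\end{proof}

\section{Proof of Theorem~\ref{t.zd}}\label{s.zd}

For part (a), approximate each $f_i$ by a function $g_i$ with ULE, using Theorem~\ref{t.main}. The tensor products of the one-dimensional eigenvectors form a uniformly localized eigenbasis for the sampling function $\sum_ig_i(\om_i)$.

For part (b), let $d\ge4$. We first recall the noncommutative second Chern number; compare \cite{psb}. Consider operators $X$ on $\ell^2(\Z^d;\C^M)$ for which one of the norms
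\begin{equation}\label{e.norms}
\sup_{m,n}e^{\kappa|m-n|}\|X(m,n)\|,\qquad\kappa>0,
\end{equation}
is finite. They form an algebra. Fix a Banach limit and set
\[
\mathcal T(X)=\operatorname*{Lim}_{L\to\infty}\frac1{(2L+1)^d}\sum_{n\in[-L,L]^d}\tr X(n,n),\qquad(\partial_jX)(m,n)=i(m_j-n_j)X(m,n).
\]
Then $\mathcal T(XY)=\mathcal T(YX)$, because the two sums differ by $O(L^{d-1})$. The $\partial_j$ are commuting derivations with $\mathcal T\circ\partial_j=0$. For an orthogonal projection $P$ in the algebra, let
\[
\Ch(P)=\sum_{\pi\in S_4}\operatorname{sgn}(\pi)\,\mathcal T\big(P\,\partial_{\pi(1)}P\,\partial_{\pi(2)}P\,\partial_{\pi(3)}P\,\partial_{\pi(4)}P\big).
\]
In the notation of differential forms in the first four directions, this is $\mathcal T(P(\mathrm dP)^4)$.

If $P$ is translation invariant, the Fourier transform turns $\partial_j$ into $\partial/\partial k_j$, and $\mathcal T$ into the average of the trace over $k\in\T^d$. By the Chern--Weil formula, $\Ch(P)$ is then a nonzero multiple of the integral of the Chern character $\mathrm{ch}_2$ of the bundle $\operatorname{Ran}P(k)$ over $\T^4\times\{0\}$. We denote this integral, for a bundle $F$, by $c(F)$.

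\begin{lemma}\label{l.chern}
{\rm (i)} $\Ch$ is constant along any path of projections that is $C^1$ in one of the norms \eqref{e.norms}.

{\rm (ii)} If $\operatorname{Ran}P$ has a uniformly localized orthonormal basis, then $\Ch(P)=0$.
\end{lemma}

\begin{proof}
(i) The derivative of $\Ch(P)$ along the path is
\[
\mathcal T\big(\dot P(\mathrm dP)^4\big)+\sum_{j=0}^3\mathcal T\big(P(\mathrm dP)^j\,\mathrm d\dot P\,(\mathrm dP)^{3-j}\big).
\]
Since $\mathcal T\circ\mathrm d=0$, the $j$-th summand equals $\pm\mathcal T((\mathrm dP)^{j+1}\dot P(\mathrm dP)^{3-j})$. So only traces of products of five derivatives of $P$ occur. Each derivative anticommutes with the involution $2P-1$. Hence so does each such product, and its trace vanishes.

(ii) Each site is the center of at most $M'$ basis vectors $u_j$. Assign to the $u_j$ distinct standard basis vectors of $\ell^2(\Z^d;\C^{M'})$ located at their centers. Let $v$ map these vectors to the corresponding $u_j$ and annihilate the other standard basis vectors. Then $v$ has exponentially decaying entries, $vv^*=P$, and $Q=v^*v$ is diagonal. For $0\le s\le\pi/2$, put $w_s=\binom{v\cos s}{Q\sin s}$. Since $w_s^*w_s=Q$, the operators $w_sw_s^*$ form a smooth path of projections from $P\oplus0$ to $0\oplus Q$. As $\partial_jQ=0$, the claim follows from (i).
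\end{proof}

If a periodic self-adjoint operator $X$ with continuous Bloch symbol is invertible, we denote by $F_+(X)$ the bundle of positive spectral subspaces of the symbol. Its isomorphism class is unchanged by homotopies through invertible self-adjoint symbols. It is also unchanged by congruences $X\mapsto G^*XG$ with $G$ an invertible continuous symbol, since any subbundle of maximal rank on which $X$ is positive definite projects isomorphically onto $F_+(X)$.

\begin{lemma}\label{l.model}
For some $p$, there is an invertible, real symmetric, translation invariant operator $\mathsf A$ of finite range on $\ell^2(\Z^d;\C^p)$ with $c(F_+(\mathsf A))\neq0$.
\end{lemma}

\begin{proof}
Pull back the rank two Hopf bundle on $S^4$ by a map $\T^4\to S^4$ of degree one, and then by the projection $\T^d\to\T^4$. This gives a bundle $F$ with $c(F)\ne0$. It is isomorphic to the range of a continuous family of orthogonal projections $\Pi(k)$. Approximating $2\Pi(k)-1$ by a Hermitian trigonometric polynomial, we obtain an invertible finite range operator $h$ with $F_+(h)\cong F$.

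Write $h=h_1+ih_2$, where $h_1,h_2$ have real entries, and put $\mathsf A=\left(\begin{smallmatrix}h_1&-h_2\\h_2&h_1\end{smallmatrix}\right)$. This operator is real symmetric, and a constant unitary matrix conjugates it to $h\oplus\bar h$. The symbol of $\bar h$ is $\overline{h(-k)}$. Complex conjugation preserves $\mathrm{ch}_2$, and $k\mapsto-k$ preserves the orientation of $\T^4$. Hence $c(F_+(\mathsf A))=2c(F)$.
\end{proof}

\begin{lemma}\label{l.realize}
For all large $N$, there is an $N\Z^d$-periodic $V$ such that $H_V$ is invertible and $c(F_+(H_V))\neq0$.
\end{lemma}

\begin{proof}
Consider the graph with vertex set $\Z^d\times\{1,\dots,p\}$ in which distinct $x,y$ are joined if $\mathsf A(x,y)\neq0$. Since $d\ge3$, general position allows us to draw it $\Z^d$-periodically in $\R^d$ without crossings. We draw the vertices as disjoint closed axis-parallel cubes. We draw the edges as disjoint simple polygonal arcs with axis-parallel sides, which meet the cubes only at their endpoints. On each edge $e$, mark a point in the interior of one side, again periodically.

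Apply the map $z\mapsto\lfloor Nz\rfloor$ coordinatewise to this drawing, and let $z_e\in\Z^d$ be the image of the marked point on $e$. For large $N$, removing the sites $z_e$ from the image leaves finite connected sets $S_x\subset\Z^d$, one for each vertex, no two of which are adjacent. If $e$ joins $x$ and $y$, then $z_e$ has exactly two neighbors in $S=\bigcup S_x$, one in $S_x$ and one in $S_y$. The configuration is $N\Z^d$-periodic.

For $e=xy$ and $n\in S_x$, let $\deg(n)$ be the number of neighbors of $n$ in $S_x$, and put
\[
b_e=\mathsf A(x,y)\,|S_x|^{1/2}|S_y|^{1/2},\qquad u(n)=\mathsf A(x,x)-|S_x|^{-1}\sum_{e'\ni x}b_{e'}.
\]
For small $t>0$, define
\[
V(n)=\begin{cases}-\deg(n)+tu(n),&n\in S,\\-(tb_e)^{-1},&n=z_e,\\t^{-2},&\text{otherwise.}\end{cases}
\]
With respect to $\ell^2(S)\oplus\ell^2(\Z^d\setminus S)$, we have
\[
H_V=\begin{pmatrix}K+tu&\Gamma\\\Gamma^*&Y\end{pmatrix}.
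\]
Here $K\le0$ is the direct sum of the graph Laplacians of the sets $S_x$. Its kernel has the orthonormal basis $\chi_x=|S_x|^{-1/2}1_{S_x}$, and zero is isolated in its spectrum.

The diagonal entries of $Y$ have modulus at least a constant times $t^{-1}$. So $Y$ is invertible and is homotopic through invertible operators to its diagonal part. In particular, $F_+(Y)$ is trivial. By a Neumann series, $Y^{-1}=-t\sum_eb_e\langle\delta_{z_e},\cdot\rangle\delta_{z_e}+O(t^2)$ in norm. The Schur complement of $Y$ is therefore
\[
K+tu-\Gamma Y^{-1}\Gamma^*=K+t\Big(u+\sum_eb_e\langle\Gamma\delta_{z_e},\cdot\rangle\Gamma\delta_{z_e}\Big)+O(t^2).
\]
We have $\langle\chi_x,\Gamma\delta_{z_e}\rangle=|S_x|^{-1/2}$ if $x\in e$, and this product is zero otherwise. So the compression of the operator in parentheses to $\ker K$ is exactly $\mathsf A$ in the basis $\{\chi_x\}$.

On $(\ker K)^\perp$, the compression of the Schur complement is negative definite, uniformly for small $t$. Taking a second Schur complement, we see that $H_V$ is congruent to
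\[
\big(t\mathsf A+O(t^2)\big)\oplus(\text{a negative definite operator})\oplus Y.
\]
All operators involved are periodic and have continuous symbols. For small $t$, it follows that $H_V$ is invertible and that $F_+(H_V)$ is isomorphic to the sum of $F_+(\mathsf A)$ and a trivial bundle.
\end{proof}

Take $V$ from Lemma~\ref{l.realize}, and let $\eps=\dist(0,\sigma(H_V))$. Group the sites into period cells, so that $\ell^2(\Z^d)$ becomes $\ell^2(\Z^d;\C^{N^d})$. If $\|V'-V\|_\infty<\eps$, the operators $H_s=H_V+s(V'-V)$, $0\le s\le1$, are uniformly invertible. Their positive spectral projections $P_s$ are integrals of the resolvent over a fixed contour.

By the Combes--Thomas estimate \cite[Chapter~10]{aw}, the resolvents on this contour have exponentially decaying entries, uniformly in $s$. So $P_s$ is a $C^1$ path in one of the norms \eqref{e.norms}, and $\Ch(P_1)=\Ch(P_0)\neq0$. If $H_{V'}$ had ULE, its eigenvectors with positive eigenvalues would contradict Lemma~\ref{l.chern}(ii).

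Finally, a Cantor group with a minimal translation has arbitrarily large quotients $\Z/N\Z$ on which $T$ acts by adding one. For such $N$, the potential $V$ is generated by a continuous function on $\Omega^d$, and no sampling function within $\eps$ of that function has ULE. \hfill\qedsymbol

\section{Open Problems}

We end with some questions that our arguments leave unanswered. The first concerns the dimensions between Theorem~\ref{t.main} and Theorem~\ref{t.zd}(b).

\medskip

\textit{Problem 1.} Is ULE dense among limit-periodic potentials on $\Z^2$ and $\Z^3$?

\medskip

The obstruction of Section~\ref{s.zd} is absent in these dimensions, where the Bloch bundles of real periodic operators are trivial \cite{dng}. What is missing is a substitute for Lemma~\ref{l.barrier}.

Avila's theorem \cite{a} on positive Lyapunov exponents holds for all nonzero couplings at once, whereas our separation of spectra is tuned to a single coupling.

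\medskip

\textit{Problem 2.} Is there a sampling function $f$ on a Cantor group such that $\lambda f$ has ULE for every $\lambda\ne0$?

\medskip

Let $r(\eps)$ be the supremum of the decay rates of limit-periodic potentials with ULE and norm at most $\eps$. Theorems~\ref{t.main} and \ref{t.rate} show that $r(\eps)/\eps^2$ stays between $10^{-9}+o(1)$ and $1/4$ as $\eps\to0$.

\medskip

\textit{Problem 3.} Does $r(\eps)/\eps^2$ converge to $1/4$?

\end{document}
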